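\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hG}{\widehat{\Gamma}}

\begin{document}

\begin{center}
\Large{A Gromov-Witten formula for volumes}
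\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Riemann-Roch formula computes the volume of a nef line bundle, but not that of an arbitrary big one. Let $X$ be a Fano manifold. We prove that the missing correction is supplied by the genus $0$ Gromov-Witten invariants of $X$: the volume of every big class is the leading asymptotic term of the pairing of the $J$-function with the Gamma class. No assumption is made on the singularities of the birational models of $X$. In particular the volume function and the movable cone of a Fano manifold are symplectic deformation invariants. The proof uses virtual localization to identify this pairing, up to an elementary factor, with the limiting Hilbert function of the jets of the Cox ring of $X$.
\end{abstract}

\section{Introduction}

The volume of a line bundle $L$ on a complex projective manifold $X$ of dimension $n$ is
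\begin{align*}
\vol(L)=\limsup_{m\to\infty}\frac{h^0(X,L^{\otimes m})}{m^n/n!}.
\end{align*}
It extends to a continuous homogeneous function of a real divisor class $\omega$, and $\omega$ is called big if $\vol(\omega)>0$ (see \cite{laz}). For nef classes the higher cohomology is negligible, and Hirzebruch-Riemann-Roch gives
\begin{align}
\frac{\vol(\omega)}{n!}=\int_X e^\omega . \label{hrr}
\end{align}
Outside the nef cone (\ref{hrr}) fails in general. If $X$ is Fano, the volume of a big class is a self-intersection number on another birational model of $X$. This model is reached by flips and divisorial contractions and is usually singular.

The virtual Kawasaki formula of Tonita \cite{ton} was devised in order to express holomorphic Euler characteristics on spaces of stable maps through cohomological Gromov-Witten invariants (see \cite{gito}). We show that the same invariants also compute, asymptotically, actual dimensions of spaces of sections. They correct (\ref{hrr}) on the whole big cone.

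From now on $X$ is a Fano manifold and $c_1=c_1(T_X)$. For $\omega\in H^2(X,\RR)$ put
\begin{align}
Z(\omega)=\int_X\hG\, e^{\omega}+\sum_{\beta\neq 0}e^{-\omega\cdot\beta}\int_{[X_{0,1,\beta}]^{vir}}\frac{ev^*(\hG\, e^\omega)}{1+\psi}. \label{Z}
\end{align}
The notation is as follows. The class $\beta$ runs through the lattice $N_1$ dual to $\Pic X$. The stack $X_{0,1,\beta}$ parametrizes genus $0$ stable maps of numerical class $\beta$ with one marked point, $ev$ is the evaluation map, and $\psi$ is the class of the cotangent line. The Gamma class is $\hG=\prod_a\Gamma(1+\delta_a)$, where $\delta_a$ are the Chern roots of $T_X$. Thus $Z$ is the pairing of $\hG$ with Givental's $J$-function at $z=-1$. Up to normalization it is the central charge of $\mathcal{O}_X$ in the sense of \cite{iri,kkp}. It solves the quantum differential equations and converges for all $\omega$.

\begin{theorem}\label{main}
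Let $X$ be a Fano manifold. Then $Z(\omega)>0$ for all $\omega\in H^2(X,\RR)$, and for every big class $\omega$
\begin{align}
\frac{\vol(\omega)}{n!}=\lim_{r\to+\infty}\frac{Z(r\omega)}{r^n}.
\end{align}
\end{theorem}

For ample $\omega$ the limit follows at once from (\ref{hrr}). In general the terms of $Z(r\omega)$ with $\omega\cdot\beta<0$ grow exponentially with $r$, and the theorem says that their sum converts $\int_X\omega^n$ into the volume.

\begin{corollary}\label{cor}
A symplectic deformation equivalence between Fano manifolds identifies their volume functions, their effective cones and their movable cones.
\end{corollary}

Theorem \ref{main} comes from a geometric description of $Z(\omega)$ itself. Let $\rho$ be the Picard number of $X$ and $N=n+\rho$. The Cox ring $\bigoplus_{L\in\Pic X}H^0(X,L)$ is finitely generated by \cite{bchm}. Choose generators $x_1,\dots,x_M$ of nonzero degrees $\chi_i\in\Pic X$, and let $V\subset\Aff^M$ be its spectrum. The torus $\TT=\mathrm{Hom}(\Pic X,\CC^*)$ acts on $V$. The semistable locus of any ample class is the universal torsor $P\subset V$. It is smooth of dimension $N$, the action on it is free, and $P/\TT=X$.

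Let $\Sigma_k$ be the closure of the jet space $P(\CC[t]/t^k)$ in $(\CC[t]/t^k)^M$, and let $R_k$ be its coordinate ring. The coefficient $x_{i,j}$ of $t^j$ in $x_i(t)$ has degree $(\chi_i,j)$. So $R_k$ is a domain of dimension $Nk$, graded by pairs $(L,w)\in\Pic X\times\mathbb{N}$. For $k\geq 2$ and a big class $\omega$ choose $L_h\in\Pic X$ with $hL_h\to\omega$ as $h\to 0^+$, and put
\begin{align*}
\cH_k(\omega)=\lim_{h\to0^+}h^{Nk-\rho}\sum_w e^{-hw}\dim R_k(L_h,w).
\end{align*}
By the theory of Newton-Okounkov cones \cite{kk} the limit exists. It is the integral of $e^{-w}$ over the slice of a convex cone above $\omega$. Hence $\cH_k$ is continuous and, by Pr\'ekopa's theorem, log-concave. We extend it by zero to the classes which are not big, and normalize it by
\begin{align*}
Z_k(\omega)=(k-1)!^{\,N}\,\cH_k(\omega+c_1\log k).
\end{align*}
Finally, let $\Lambda\subset N_1$ be the finite set of classes $\gamma$ which have $c_1\cdot\gamma=1$ and are nonnegative on all effective divisors.

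\begin{theorem}\label{jets}
There are positive integers $n_\gamma$, $\gamma\in\Lambda$, such that for all $\omega\in H^2(X,\RR)$
\begin{align}
\lim_{k\to\infty}Z_k(\omega)=\exp\Big(-\sum_{\gamma\in\Lambda}n_\gamma e^{-\omega\cdot\gamma}\Big)Z(\omega). \label{lim}
\end{align}
In particular the right hand side is log-concave.
\end{theorem}

\begin{remark}
The numbers $n_\gamma$ are Samuel multiplicities of the arc space of $V$. For a quartic threefold $\Lambda$ has one element and $n_\gamma=24$, which is the familiar factor in the mirror theorem for index one.
\end{remark}

\begin{remark}
For toric $X$ the function $Z$ is the integral of $e^{-W}$ over the positive real locus of the mirror \cite{iri}, and Theorem \ref{main} follows by tropicalizing this integral. Such tropical limits are studied in \cite{agis}. The relation between quantum cohomology and the minimal model program of a toric variety is described in \cite{gw}. We use no mirror here. The invariance of volumes and movable cones in \emph{algebraic} families of Fano varieties is due to de Fernex and Hacon \cite{dfh}. For recent work on the symplectic invariance of rational connectedness of Fano manifolds see \cite{wu}.
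\end{remark}

\begin{remark}
The idea that $Z$ should be a regularized volume of a space of holomorphic discs goes back to Givental \cite{giv}. It underlies the Gamma conjectures \cite{ggi}, and it is developed for toric quotients in \cite{cpz}. Theorem \ref{jets} is a precise form of it. The averaging which produces the shift $c_1\log k$ is that of Demailly \cite{dem}. Jets were recently used to construct rational curves in characteristic zero \cite{dong}. The finite dimensional model of discs used below is a variant of Drinfeld's \cite{dri}. The main new step is the uniform degree estimate of Lemma \ref{degree}.
\end{remark}

\begin{remark}
The $J$-function of $X$ is the limit as $q\to1$ of its K-theoretic $J$-function; this is deduced from \cite{gito} in \cite{mr}. So the quantum K-theory of $X$ determines the volume function as well. Our proof needs the ampleness of $c_1$. It gives no formula for adjoint classes on an arbitrary projective manifold.
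\end{remark}

The letter $C$ denotes positive constants whose value may change from line to line. They never depend on $k$ or on the curve class.

\section{Proof of Theorem \ref{main}}

In this section we assume Theorem \ref{jets}, and we write $Z_\infty$ for the right hand side of (\ref{lim}). It is a log-concave real analytic function which is not identically zero. The set where it is positive is therefore convex and dense, so it is everything. Hence $Z>0$.

The bundle $\Omega=T^*P/\TT$ on $X$ has rank $N$ and determinant $K_X$. The jet space of $P$ is a tower of affine bundles over $P$. Therefore $R_k(L,w)\subset H^0(X,E_w\otimes L)$, where $E_w$ is a vector bundle filtered by the bundles
\begin{align*}
\bigotimes_{l=1}^{k-1}S^{m_l}\Omega,\qquad \sum_l l\,m_l=w.
\end{align*}
Fix a smooth birational model $X'\to X$ on which $\Omega$ is filtered by line bundles $\ell_1,\dots,\ell_N$. On $X'$ the bundle $E_w$ is filtered by the line bundles $\sum_{a,l}m_{a,l}\ell_a$ with $\sum_{a,l} l\,m_{a,l}=w$. Let $r(L,w)$ be the rank of the subsheaf of $E_w\otimes L$ generated by $R_k(L,w)$. The induced filtration of this subsheaf has $r(L,w)$ nonzero graded pieces, so
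\begin{align}
\dim R_k(L,w)\leq\sum h^0\Big(X',L+\sum_{a,l}m_{a,l}\ell_a\Big), \label{gr}
\end{align}
where the sum is over $r(L,w)$ of the multi-indices $(m_{a,l})$.

Give a multi-index the mass $(k-1)!^{\,N}h^{N(k-1)}e^{-hw}$. As $h\to0$ the total mass tends to $1$, and the numbers $hm_{a,l}$ become independent exponential random variables of mean $1/l$. The variables $g_a=\sum_l hm_{a,l}-\log k$ then have all moments bounded uniformly in $k$. Let $hL_h\to\omega+c_1\log k$. Since $\sum\ell_a=-c_1$, the line bundles in (\ref{gr}), multiplied by $h$, tend to $\omega+\sum_a g_a\ell_a$. Put
\begin{align*}
\sigma_k(\omega)=\limsup_{h\to0}\,(k-1)!^{\,N}h^{N(k-1)}\sum_we^{-hw}r(L_h,w)\in[0,1].
\end{align*}
The volume on $X'$ satisfies $|\vol(\alpha)-\vol(\alpha')|\leq C(|\alpha|+|\alpha'|)^{n-1}|\alpha-\alpha'|$, by \cite[Theorem 2.2.44]{laz}. So (\ref{gr}) gives
\begin{align}
Z_k(\omega)\leq\sigma_k(\omega)\frac{\vol(\omega)}{n!}+C(1+|\omega|)^{n-1}. \label{up}
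\end{align}
In the other direction, $R_k$ contains the Cox ring. We can multiply $r(L,w)$ generically independent elements of $R_k(L,w)$ by arbitrary sections of a line bundle $L'$. This gives $\dim R_k(L+L',w)\geq r(L,w)\,h^0(X,L')$, and so
\begin{align}
Z_k(\omega+\omega')\geq\sigma_k(\omega)\frac{\vol(\omega')}{n!}. \label{down}
\end{align}

Formula (\ref{Z}) shows that $Z_\infty(sc_1)=\vol(sc_1)/n!+O(s^{n-1})$ as $s\to+\infty$. By (\ref{up}) we get $\liminf_k\sigma_k(sc_1)\geq1-C/s$. Now (\ref{up}) and (\ref{down}) yield
\begin{align*}
\Big(1-\frac Cs\Big)\frac{\vol(\omega-sc_1)}{n!}\leq Z_\infty(\omega)\leq\frac{\vol(\omega)}{n!}+C(1+|\omega|)^{n-1}.
\end{align*}
Taking $s=(1+|\omega|)^{1/2}$ we obtain, for all real classes,
\begin{align*}
\Big|Z_\infty(\omega)-\frac{\vol(\omega)}{n!}\Big|\leq C(1+|\omega|)^{n-1/2}.
\end{align*}
If $\omega$ is big then $\omega\cdot\gamma>0$ for all $\gamma\in\Lambda$, so $Z_\infty(r\omega)/Z(r\omega)\to1$. This proves Theorem \ref{main}.

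\begin{proof}[Proof of Corollary \ref{cor}]
The function $Z$ is determined by the Chern classes and the small quantum product. These are symplectic deformation invariants, because algebraic and symplectic Gromov-Witten invariants agree \cite{sie}. For any $\omega$ there is $s_0$ such that $\omega+sc_1$ is big exactly for $s>s_0$. On this half-line the function $\lim_r r^{-n}Z(r(\omega+sc_1))$ is positive and continuous, and it tends to $0$ as $s\to s_0$. Thus $Z$ determines $s_0$. So it determines the big cone, its closure the effective cone, and the volume function. By \cite{fkl}, a big class $\omega$ is movable if and only if $\vol(\omega-E)<\vol(\omega)$ for every nonzero effective real divisor $E$.
\end{proof}

\section{Proof of Theorem \ref{jets}}

We compute $\cH_k$ by localization. Near a fixed point, a point of $\Sigma_k$ is a disc which satisfies the equations of $V$ up to an error divisible by $t^k$. The discs which satisfy them exactly give the Gromov-Witten invariants. The difficulty is to control the error uniformly in the curve class. We begin with some background and with two lemmata which provide this control.

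\subsection{Background}

Let $\CC^*$ act on the fibers of a vector bundle $E$ with nonzero weights, which we call \emph{levels}. Let $W$ be an invariant cycle in $E$, or in its completion along the zero section. Its equivariant Segre class is
\begin{align*}
s(W)=0_E^{!}[W]\,/\,e(E).
\end{align*}
We set the equivariant parameter equal to $1$, so a line bundle of level $l$ and Chern class $\delta$ contributes $l+\delta$ to $e(E)$. The class $s(W)$ does not depend on the embedding. It is unchanged by equivariant flat degenerations, and it commutes with proper push-forward and smooth base change.

Our formal schemes will be affine. The sum of the weight spaces of the ring of such a formal scheme is finitely generated over its Noetherian part of weight zero. By Grothendieck's existence theorem, equivariant closed subschemes and projective families are algebraic over this ring, and intersection theory applies to them as in \cite[Section 20.1]{ful}.

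Let $\KK$ be the completed algebraic closure of $\CC((\lambda))$. An element of $\KK$ is \emph{integral} if its absolute value is at most $1$, and \emph{small} if it is less than $1$. For vectors and polynomials these words refer to all coefficients. Points of a completion are understood to be $\KK$-points with small normal coordinates. The degree of an affine cycle is the degree of its projective closure. By B\'ezout's inequality, imposing $O(e)$ equations of bounded degree multiplies the total degree of a variety by at most $C^e$.

\subsection{Approximate discs}\label{approx}

Cover $P$ by finitely many \emph{charts} of the following form. The coordinates are divided as $x=(u,v)$ with $u\in\Aff^N$. There is a vector $F$ of $M-N$ homogeneous equations of $V$, with Jacobian $\Delta=\det F_v$, such that $\{F=0,\ \Delta\neq0\}$ is open in $P$. Fix a chart.

Let $\cL_e$ be the variety of the following data: a monic polynomial $p(t)$ of degree $e$, and classes $u,\Phi \bmod p^3$ and $v\bmod p^2$, such that
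\begin{align*}
\Delta(u,v)\equiv p\cdot(\text{unit})\bmod p^2,\qquad \mathrm{adj}(F_v)\,\big(F(u,v)-\Phi\big)\equiv0\bmod p^3 .
\end{align*}
We use the coefficients of $p$ and of the remainders as coordinates. Let $x(t)$ be defined in the $p$-adic completion, with $\Delta(x)=p\cdot(\text{unit})$. It gives a point of $\cL_e$ with $\Phi=F(x)$. Conversely, take a point of $\cL_e$ and any $p$-adic lifts of $u$ and $\Phi$. By Hensel's lemma there is a unique lift of $v$ with $F(u,v)=\Phi$. The same holds over Artinian rings. So the formal neighbourhood of $x$ is the product of that of its image in $\cL_e$ with the free coefficients of the quotients of $u$ and $\Phi$ by $p^3$ (compare \cite{dri}).

In particular $\cL_e$ is smooth. Its dimension is $(3M-1)e$, since the pairs $(p,x\bmod p^3)$ form a variety of dimension $3Me$ which maps onto it with fibers of dimension $e$. If $p$ is a product of coprime factors, then by the Chinese remainder theorem $\cL_e$ is \'etale locally the product of the corresponding varieties.

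Let $\overline{\cL}_e$ be the closure of $\cL_e$ in its affine space, and let $\cC_e$ be the normal cone of $\{\Phi=0\}$ in $\overline{\cL}_e$. Its points are pairs $(b,\Psi)$, where $\Psi$ is a vector modulo $p^3$. Its degree is at most $C^e$. A fiber of $\cC_e$ over $\cL_e$ is a product of cones, one for each distinct root of $p$. Hence:

\medskip
\noindent$(*)$ \emph{This fiber is stable under multiplication by every unit modulo $p^3$ which is a constant at each root of $p$.}

\begin{lemma}\label{conic}
For each $m$ there are $\eta_m>0$ and an algebraic correspondence between $\overline{\cL}_m$ and $\cC_m$ with the following properties. Every integral point $b$ with $0<\delta=|\Phi(b)|<1$ corresponds to a point $(b',\Psi)$ with
\begin{align*}
|b'-b|\leq\delta^{\eta_m},\qquad|\Psi-\Phi(b)|\leq\delta^{1+\eta_m}.
\end{align*}
A given $(b',\Psi)$ comes from at most $C^m$ such points $b$.
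\end{lemma}

\begin{proof}
Choose a coordinate $\sigma$ of $\Phi$ with $|\sigma(b)|=\delta$. Let $\mathcal M$ be the closure of the graph of $\Phi/\sigma$. Its fiber $\{\sigma=0\}$ is a hyperplane section of $\cC_m$. Choose a linear projection $\pi$ which is a Noether normalization of this fiber. Then $(\pi,\sigma)$ is finite on the $\sigma$-adic completion of $\mathcal M$, of degree at most $C^m$, and it is surjective on every component.

Consider the preimage of the disc $\{\pi=\pi(b),\ |\sigma|\leq\delta\}$. Its connected component through $b$ maps onto the disc, so it contains a point $(b',\Psi')$ with $\sigma=0$. Each coordinate satisfies a fixed monic equation whose coefficients vary by at most $\delta$ on the disc. Hence it varies by at most $\delta^{\eta_m}$ on the component. Put $\Psi=\sigma(b)\Psi'$. Once the coordinate $\sigma$ is chosen, $(b',\Psi)$ determines $\sigma(b)$ and $\pi(b)$. This gives the last assertion.
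\end{proof}

On the open set $p(0)\neq0$ of $\cL_e$ define a vector $G\bmod p^3$ by
\begin{align*}
\Phi\equiv\lambda\,t^kG\bmod p^3 .
\end{align*}
Let $\cN_{e,k}$ be the flat limit as $\lambda\to0$ of the closure of the graph of $G$ over $\cL_e$. The defining equations have degree about $k$, so B\'ezout's inequality loses a large power of $k$. The next lemma reduces the loss.

\begin{lemma}\label{degree}
Fix an integer $\mu\geq2$. There is a constant $C$, depending on $\mu$, with the following property for $e\geq1$, $k\geq Ce$ and any $j\geq0$. The components of $\cN_{e,k}$ on which $p$ generically vanishes at $t=0$ to order at most $j\mu$ have total degree, with multiplicities, at most
\begin{align*}
C^e\sum_{i\leq j}k^i/i!\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $\ell$ be a general linear projection to $\Aff^{\dim\cL_e}$, and let $\ell_0$ be a very general complex point. After a finite base change in $\lambda$ and normalization, the special fiber of our family is generically reduced, so $\ell$ is \'etale over $\ell_0$. Hence the integral points of the graph with $\ell-\ell_0$ small form a disjoint union of open polydiscs, each mapped isomorphically by $\ell$. There is one for each point of $\cN_{e,k}$ over $\ell_0$, counted with multiplicity.

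In the same way we may assume that any prescribed finite set of algebraic functions consists of functions which are single valued and have constant absolute value on each polydisc. We apply this to all the functions which occur below, for instance the roots of $p$ and their differences. We have to count the polydiscs $\cT$ on which $p$ has at most $j\mu$ small roots. We will move each of them slightly, onto a variety of low degree.

\emph{Step 1: grouping the roots.} List the small roots with multiplicity, in such an order that the roots in any disc are consecutive. Call every $\mu$-th one a \emph{centre}. Let $q$ be the monic polynomial whose roots are the centres, and let $i\leq j$ be its degree.

For a small $\zeta$ with $\zeta q(\zeta)\neq0$, let $U$ be the largest open disc around $\zeta$ which contains no zero of $tq$. Let $p_U$ be the factor of $p$ with roots in $U$. Then $\deg p_U<\mu$, and $|t|$ and $|q|$ are constant on $U$. A disc of small points with $m\geq1$ zeros of $tq$ contains fewer than $2m\mu$ roots of $p$. Integrating this over the radii of the discs around $U$ gives
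\begin{align}
|p/p_U|\geq|tq|^{2\mu}\quad\text{on }U. \label{net}
\end{align}
Let $B$ be a large constant depending on $\mu$, to be chosen in Step 3. Call a small point $\zeta$ \emph{crowded} if $|q(\zeta)|\leq|\zeta|^{k/B}$. The centres are crowded, and in each disc $U$ either all points are crowded or none is. Write $p=p_0p_1$, where $p_0$ has the crowded roots. The roots of $p_1$ fall into \emph{clusters}: one for each uncrowded disc $U$ which contains roots, and one consisting of all roots of absolute value $1$.

\emph{Step 2: the crowded roots.} For a constant $B'$ depending on $\mu$ and $B$ we have
\begin{align*}
|tq|^{B'}\leq\max\big(|p_0^3|,\ |t^kp_1^3|\big)\quad\text{for }|t|\leq1 .
\end{align*}
Indeed, at an uncrowded small point $|p_0|\geq|tq|^{2\mu}$ by (\ref{net}). At a crowded point $|p_1|\geq|tq|^{2\mu}$ and $|t^k|\geq|q|^B$. If $|t|=1$ then $|p_0|=1$.

Take a point of $\cT$ defined over some $\CC((\lambda^{1/m}))$. The inequality says that $(tq)^{B'}$ is integral over the ideal $(p_0^3,t^kp_1^3)$ of the regular ring $\CC[t][[\lambda^{1/m}]]$. The Brian\c{c}on-Skoda theorem \cite{ls} says that $\overline{I^2}\subset I$ for an ideal $I$ with two generators in a regular ring. So $(tq)^{2B'}\in(p_0^3,t^kp_1^3)$.

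Let $\theta$ be the remainder of $t^k$ modulo $(tq)^{2B'}$. The quotient of this division is small modulo $p_0^3$, because $k\geq Ce$ and the roots of $q$ and $p_0$ are small. Therefore
\begin{align*}
\theta\equiv t^k(1+p_1^3\,a)\bmod p_0^3
\end{align*}
with $a$ small. Redefine $G$ modulo $p_0^3$ by $\Phi\equiv\lambda\theta G$, and keep it unchanged modulo $p_1^3$. This divides $G$ by $1+p_1^3a$, so it changes $G$ by a small amount.

\emph{Step 3: the clusters.} Let $U$ be a disc of a cluster and let $\epsilon$ be the value of $|t|$ on it. The part of our point at $p_U$ is an integral point $b$ of $\overline{\cL}_m$ with $m<\mu$. Multiplication by $t^{\pm k}$ modulo $p_U^3$ has norm at most $\epsilon^{\pm k-3\mu}$. Hence $\delta=|\Phi(b)|\leq\epsilon^{k-3\mu}$.

Replace $b$ by the point $b'$ of Lemma \ref{conic}, and define $G$ at this cluster by $\Psi\equiv\lambda t^kG$. Keep the data at the other roots. By the Chinese remainder theorem, the coordinates of the whole point, including $G$, change by at most
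\begin{align*}
\delta^{\eta_m}\,\epsilon^{-C\mu}\,|\mathrm{Res}(p_U,p/p_U)|^{-C},
\end{align*}
where this $C$ is an absolute constant. Since $U$ is not crowded, (\ref{net}) shows that the resultant has absolute value at least $\epsilon^{2\mu^2(1+k/B)}$. The radius of $U$ is at least $\epsilon^{1+k/B}$. If $B$ and $k$ are large in terms of $\mu$, the change is therefore small, the new roots remain in $U$, and $b'\in\cL_m$. Do this for all the discs in turn.

Treat the cluster of roots of absolute value $1$ in the same way. It may be large. But here $t$ and the resultant are units and $\delta\leq|\lambda|$, so the change is small whatever the value of $\eta_m$.

\emph{Step 4: counting.} The modified point lies on the variety $\cA$ of tuples consisting of a point of $\cL_e$ with $p(0)\neq0$, a coprime factorization $p=p_0p_1$, a monic divisor $q$ of $p_0$ of degree $i$, and a vector $G\bmod p^3$, such that:
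\begin{itemize}
\item $\theta$ is invertible modulo $p_0$, and $\Phi\equiv\lambda\theta G\bmod p_0^3$;
\item the part of the point at $p_1$, together with $t^kG\bmod p_1^3$, lies in $\cC_{\deg p_1}$.
\end{itemize}
We have $\dim\cA\leq\dim\cL_e$. By $(*)$, in the second condition we may replace $t^k$ by any unit $\theta_1$ modulo $p_1^4$ with $t\theta_1'\equiv k\theta_1\bmod p_1^3$. These are $O(e)$ equations of bounded degree. The only remaining equations of large degree define the graph of $q\mapsto\theta$. The coefficients of $\theta$ are symmetric polynomials of degree at most $k$ in the $i$ roots of $q$, so this graph has degree at most $k^i/i!$. Hence $\deg\cA\leq C^ek^i/i!$.

The modification is an analytic map $\cT\to\cA$ which changes $\ell$ by a uniformly small amount. By the contraction principle its image contains a point with $\ell=\ell_0$. There are at most $\deg\cA$ such points. Each of them determines $q$, $p_0$ and the clusters. So by Lemma \ref{conic} it comes from at most $C^e$ polydiscs $\cT$. Summing over $i\leq j$ proves the lemma.
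\end{proof}

\subsection{Localization}

We turn to the proof of Theorem \ref{jets}. The Laplace transform of $\cH_k$ is the equivariant multiplicity $m_k(A)$ of $\Sigma_k$, for the weights $\chi_i\cdot A+j$ of the coordinates $x_{i,j}$. A Gr\"obner degeneration to coordinate subspaces gives
\begin{align}
m_k(A)=\sum_{|I|=Nk}m_I\prod_{(i,j)\in I}\frac1{\chi_i\cdot A+j},\qquad m_I\geq0,\quad\sum_I m_I\leq\deg\Sigma_k\leq C^k . \label{mult}
\end{align}
Put $\omega_k=\omega+c_1\log k$. All estimates below are locally uniform in $\omega$, and $\cH_k$ is continuous. So we may assume that no $\omega_k$ lies on a hyperplane spanned by some of the $\chi_i$. By partial fractions and the Jeffrey-Kirwan formula \cite{bv}, $\cH_k(\omega_k)$ is the sum over $\beta\in N_1\otimes\mathbb{Q}$ of the Jeffrey-Kirwan residues of $e^{\omega_k\cdot A}m_k(A)$ at $A=-\beta$, taken with respect to the chamber of $\omega_k$.

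Fix $\beta$ and give $x_{i,j}$ the level $j-\chi_i\cdot\beta$. The subspace of level zero consists of the jets $t^\beta\xi=(t^{\chi_i\cdot\beta}\xi_i)_i$. Specializing $\Sigma_k$ to its normal cone along this subspace, we see that the residue is
\begin{align}
e^{-\omega_k\cdot\beta}\int e^{\omega_k}\cap s_\beta(\Sigma_k). \label{res}
\end{align}
The integral is over the quotient by $\TT$ of the $\omega_k$-semistable part of the subspace.

Let $d=c_1\cdot\beta$. We first discard the classes with $d\geq k/C$. At most $M$ factors in (\ref{mult}) vanish at $-\beta$. For each $i$ the values of the other factors are distinct nonzero members of a progression with step $1$ and bounded denominators. So their product is at least $k!^N/C^k$ in absolute value. The residue involves only a bounded number of derivatives. Moreover $|\beta|\leq Ck$, and there are at most $k^C$ classes $\beta$. Thus these classes contribute at most $C^kk^{-k/C}$ to $Z_k(\omega)$, which tends to $0$. Here the constant in the threshold $k/C$ can be taken as large as we like.

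Now let $d<k/C$ and suppose that (\ref{res}) is nonzero. For large $k$ there is then a point $t^\beta\xi\in\Sigma_k$ at which some monomial of degree a positive multiple of $c_1$ does not vanish. We can take this monomial from a fixed finite list. Let $\chi$ run through a basis of $\Pic X$. In the Cox ring a fixed power of the monomial is a sum of products $g_+g_-$ with $\deg g_\pm=mc_1\pm\chi$. This identity holds modulo $t^k$ on $\Sigma_k$, so some product $g_+g_-$ is nonzero at $t^\beta\xi$. Hence $(mc_1\pm\chi)\cdot\beta\geq0$, and
\begin{align*}
|\beta|\leq Cd .
\end{align*}
The equations of $V$ modulo $t^k$ now force $\xi\in V$, and so $\xi\in P$. As $\TT$ acts freely on $P$, we get $\beta\in N_1$. In particular $s_\beta(\Sigma_k)$ is a class on $X$.

Put $e_l=l^\rho\prod_a(l+\delta_a)$. This is the Euler class of $TP$ placed at level $l$. For $\beta=0$ we have $s_0(\Sigma_k)=1/\prod_{l=1}^{k-1}e_l$, and Gauss's product formula gives
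\begin{align}
(k-1)!^{\,N}\,k^{c_1}\Big/\prod_{l=1}^{k-1}e_l\longrightarrow\hG . \label{gauss}
\end{align}
This is the first term of (\ref{Z}). From now on $\beta\in N_1$ satisfies $d\geq1$ and $|\beta|\leq Cd$. We put $D=C_1d$ for a large fixed integer $C_1$, and we assume that $k/D$ is larger than a suitable constant.

\subsection{Slices}

Let $S\to P$ be the pull-back of an affine bundle over $X$ with affine total space. Then $S$ is affine, and we identify $\TT$-equivariant classes on $S$ with classes on $X$. Dimensions of spaces over $S$ are counted as if the base were $X$.

Since $S$ is affine, for $\sigma\in S$ over $\xi\in P$ we can choose formal coordinates $(\tau,\nu)$ on $\Aff^M$ at $\xi$, depending algebraically and equivariantly on $\sigma$. They take values in the tangent and the normal space of $P$ respectively. We choose them so that $P=\{\nu=0\}$ and so that the formal group of $\TT$ acts on $P$ by translations of $\tau$.

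A \emph{loop} is a point $\sigma$ together with a Laurent series $\xi(t)$ which is a nilpotent deformation of the constant $\xi$. Write $\tau_l,\nu_l$ for the coefficients of $t^l$ in $\tau(\xi(t))$ and $\nu(\xi(t))$; they have level $l$. Let $\cB_k$ be the space of loops for which $x=t^\beta\xi(t)$ is a power series with $x\bmod t^k\in\Sigma_k$. Define $\cS_k\subset\cB_k$ by
\begin{align}
\tau_0=0,\qquad\tau_l=0\ \ (l\geq D),\qquad\nu_l=0\ \ (l\geq k+D). \label{slice}
\end{align}
Fix finitely many homogeneous vector fields $\partial$ on $V$ which generate $TP$, and extend them to $\Aff^M$. The following moves preserve $\cB_k$:
\begin{enumerate}
\item[(i)] moving $\sigma$;
\item[(ii)] flowing $x$ along combinations of the fields $t^j\partial$ with $j\geq D/2$;
\item[(iii)] adding to $\xi(t)$ a series of order at least $k+D$.
\end{enumerate}
To first order they change the three groups of functions in (\ref{slice}) arbitrarily. Choose one such move for each function. Induction on the order of nilpotence then shows that $\cB_k$ is the product of $\cS_k$ with the space of parameters of these moves. Moves (i) and (ii) preserve the ideal generated by all the $\nu_l$. So this ideal is generated by its restriction to $\cS_k$ and the parameters of (iii).

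The same induction applies if we discard all levels $l\geq k+D$. It compares $\cS_k$ with the product of $\Sigma_k$ and the space $E_{tail}$ of the coordinates $x_{i,j}$ with $j\geq k$ and level less than $k+D$. We obtain
\begin{align}
s_\beta(\Sigma_k)=s(\cS_k)\,e(E_{tail})\Big/\prod_{l=D}^{k+D-1}e_l . \label{compare}
\end{align}

Let $E_{low}$ be the bundle over $S$ with coordinates $\tau_l$, $0<|l|<D$. Let $E_{top}$ be the bundle with coordinates $\nu_l$, $|l-k|<D$. On tangent vectors to $\cS_k$ all the other coefficients vanish. Hence $\cS_k$ is a closed subscheme of the completion of $E_{low}\oplus E_{top}$. By the same computation and Nakayama's lemma, the coordinates of $E_{top}$ generate the ideal of all the $\nu_l$ on $\cS_k$.

Put
\begin{align*}
d^*=ND+d-\rho,\qquad r_0=\dim\cS_k-d^*=\operatorname{rk}E_{tail}-ND-d .
\end{align*}
Then (\ref{gauss}) and (\ref{compare}) give
\begin{align}
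(k-1)!^{\,N}k^{c_1-d}\,s_\beta(\Sigma_k)=\Gamma_{k,\beta}\cdot k^{r_0}s(\cS_k)\prod_{l=1}^{D-1}e_l , \label{norm}
\end{align}
where $\|\Gamma_{k,\beta}\|\leq C^d$ and $\Gamma_{k,\beta}\to\hG$ for fixed $\beta$. Here $\|\cdot\|$ is a fixed norm on $H^*(X,\RR)$.

\subsection{Exact discs}

Let $\cQ_\beta$ be the formal scheme of loops which satisfy (\ref{slice}) and for which $x$ is a power series with values in $V$. It is closed in the completion of $E_{low}$, and it contains $\cS_k\cap\{\nu=0\}$. We use the same $D$ for all classes of degree at most $d$.

A $\KK$-point of $\cQ_\beta$ is an analytic map from the closed unit disc to $V$ which sends the circle $|t|=1$ into $P$. As $X$ is proper, it has a unique expression
\begin{align}
x(t)=\prod_j(t-\epsilon_j)^{\gamma_j}\cdot y(t), \label{base}
\end{align}
where $y$ maps the whole disc to $P$, the \emph{base points} $\epsilon_j$ are small and distinct, and $0\neq\gamma_j\in N_1$. The point $y(\epsilon_j)$ is semistable for every ample class. So $\gamma_j$ is nonnegative on the ample cone, and therefore $c_1\cdot\gamma_j\geq1$ and $|\gamma_j|\leq C\,c_1\cdot\gamma_j$. The series $\log(1-\epsilon/t)$ has only negative levels. Hence $y$ is a point of $\cQ_{\beta-\sum\gamma_j}$.

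Let $\cQ^\circ_\beta$ be the locus without base points, and let $Y_\beta$ be its closure.

\begin{lemma}\label{smooth}
$\cQ^\circ_\beta$ is smooth of dimension $d^*$. For $j\leq D/2$ the map which takes a disc to its jet modulo $t^j$ is smooth on $\cQ^\circ_\beta$.
\end{lemma}

\begin{proof}
Deformations of a map from the disc to the smooth variety $P$ are unobstructed, even when the jet at $0$ is prescribed. At a $\KK$-point the effect of the moves (i) and (ii) on $\tau_0$ and on $\tau_l$, $l\geq D$, is the identity plus a small operator. So these moves bring a deformed disc back to the slice, and they do not change its jet. This proves both smoothness statements.

Glue $x^*TP$ on $|t|\leq1$ to the trivial bundle on $|t|\geq1$ by $d\tau\circ t^{-\beta}$. The result is a bundle on $\PP^1$ of rank $N$. Its degree is $d$, because $P$ has a volume form of degree $c_1$. For fixed $\sigma$, the deformations with $\tau_l=0$ for $l\geq D$ are its sections with a pole of order less than $D$ at infinity. Move (ii) shows that the corresponding $H^1$ vanishes, so there are $ND+d$ such sections. Varying $\sigma$ adds $n$ dimensions, and the condition $\tau_0=0$ removes $N$.
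\end{proof}

\begin{lemma}\label{strata}
Let $Y\subset\cQ_\beta$ be irreducible of dimension $d^*-b$. Then $b\geq0$. Equality holds exactly for the components of the images of the maps
\begin{align}
\prod_{\gamma\in\Lambda}\mathrm{Sym}^{j_\gamma}\widehat{\Aff}^1\times Y_{\beta-\sum j_\gamma\gamma}\longrightarrow\cQ_\beta \label{sym}
\end{align}
given by (\ref{base}). These maps are finite and birational onto their images. In any chart, the order of $\Delta(x(t))$ at $t=0$ for general $x\in Y$ is at most $C_0b$, where $C_0$ depends only on the charts.
\end{lemma}

\begin{proof}
Apply Lemma \ref{smooth} to $y$ in (\ref{base}). A base point $\epsilon_j\neq0$ lowers the dimension by at least $c_1\cdot\gamma_j-1\geq0$. A base point of class $\gamma_0$ at the origin lowers it by at least $c_1\cdot\gamma_0$. If $b=0$, then all $c_1\cdot\gamma_j=1$, and $y$ and the $\epsilon_j$ are general. In this case no coordinate of $y(\epsilon_j)$ vanishes. So $\chi_i\cdot\gamma_j\geq0$ for all $i$, which means that $\gamma_j\in\Lambda$. The assertion about the maps (\ref{sym}) follows from the uniqueness of (\ref{base}).

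The order of $\Delta(x)$ at $0$ is at most $C\,c_1\cdot\gamma_0+j$, where $j\leq Cd\leq D/2$ is the order of $\Delta(y)$. The condition $\mathrm{ord}\,\Delta\geq j$ has codimension at least $j/C$ in the jets of the smooth variety $P$ (see \cite{mus}). Hence $b\geq c_1\cdot\gamma_0+j/C$.
\end{proof}

\begin{lemma}\label{virtual}
We have
\begin{align*}
s(Y_\beta)\prod_{l=1}^{D-1}e_l=J_\beta,\qquad\text{where }J_\beta=ev_*\Big(\frac{[X_{0,1,\beta}]^{vir}}{1+\psi}\Big)\text{ for }\beta\neq0,\quad J_0=[X].
\end{align*}
\end{lemma}

\begin{proof}
The case $\beta=0$ is clear. For $\beta\neq0$ consider the following formal stack $\cG$. A point consists of $\sigma\in S$, a genus $0$ curve $\mathsf C\to\PP^1$ of degree one, and a stable map $\phi:\mathsf C\setminus\{\infty\}\to X$. Modulo nilpotents, $\phi$ is the constant map to the image of $\sigma$, with a tree of class $\beta$ attached over $0$. Near $\infty$, in the coordinates on $X$ induced by $\tau$, it has zero constant term and a nilpotent pole of order less than $D$. We also adjoin, as free formal parameters, the components of $\tau_1,\dots,\tau_{D-1}$ along $\TT$.

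Extend $\phi^*T_X$ over $\infty$ using the trivialization $d\tau$. When $\mathsf C$, $\sigma$ and the polar part are fixed, the deformations of $\phi$ are governed by $R\Gamma(\mathsf C,\phi^*T_X(-\infty))$. This gives $\cG$ a perfect obstruction theory. Where the polar part vanishes, the relative theory is the usual one for the graph space of $X$ with a condition at $\infty$. The fixed locus for the rotation of $\PP^1$ is therefore $X_{0,1,\beta}\times_XS$, with its usual virtual class. The Euler class of the virtual normal bundle is
\begin{align*}
(-1)(-1-\psi)\prod_{l=1}^{D-1}e_l .
\end{align*}
Its factors come from moving the node, smoothing the node, and $\tau_1,\dots,\tau_{D-1}$. The virtual dimension of $\cG$ is $d^*$.

Choose a basis $L_1,\dots,L_\rho$ of $\Pic X$ consisting of very ample bundles. Define $\cQ'$ like $\cQ_\beta$, but require only the sections of the $L_a$ to be power series. Then $\cQ'$ is closed in the completion of $E_{low}$ and contains $\cQ_\beta$ as a closed subscheme. The two have the same locus without base points. Replacing each tree by a base point, as in Givental's map from the graph space to the space of quasimaps \cite{giv}, and normalizing the trivializations of the $L_a$ by (\ref{slice}), gives a morphism $\pi:\cG\to\cQ'$. It is an isomorphism over $\cQ^\circ_\beta$.

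Choose a section of $L_1$, depending on $\sigma$, which does not vanish at the image of $\sigma$. The principal parts of the ratios of the other sections to it define a stable map to some $\PP^r\times\PP^1$. This embeds $\cG$ as a closed substack of the product of $\cQ'$ with a graph space of $\PP^r$, which is smooth and proper. So $\pi$ is proper, and $\cG$ is equivariantly embedded in a smooth stack over the completion of $E_{low}$.

We claim that the image of the locus of reducible curves has dimension less than $d^*$. By Lemma \ref{smooth}, a tree of class $\gamma$ lowers the dimension by at least $c_1\cdot\gamma-1$. Rational curves with $c_1\cdot\gamma=1$ are not free, so they lie in a proper closed subset of $X$. Meeting this subset at the base point is a further nontrivial condition. This proves the claim. As $\cQ^\circ_\beta$ is smooth of the virtual dimension, it follows that
\begin{align*}
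\pi_*[\cG]^{vir}=[Y_\beta].
\end{align*}
Now apply the virtual localization formula of \cite{grpa} to $\cG$. Its proof uses an equivariant embedding in a smooth stack, ordinary localization on that stack, and the commutativity of refined Gysin maps. All three are available here, since our smooth stack is a flat base change of the product of $E_{low}$ with the graph space. The formula gives $s(Y_\beta)=J_\beta/\prod_{l<D}e_l$.
\end{proof}

\subsection{End of the proof}

Let $\cN$ be the normal cone of $\{\nu=0\}$ in $\cS_k$. It is a cycle in $\cQ_\beta\times_SE_{top}$ with $s(\cN)=s(\cS_k)$. Let $\cN^b$ be the sum of those components whose projection to $\cQ_\beta$ has dimension $d^*-b$. By Lemma \ref{strata} only $b\geq0$ occurs. Let $W^b$ be the normal cone of $\cN^b$ along the zero section of $E_{low}$. It is an algebraic cycle with the same Segre class.

Embed $S$ in a fixed affine space. Embed $TP$ in $\Aff^M$, and embed the normal bundle of $P$ in an affine space by the differentials of the equations of $V$. Then $W^b$ becomes an affine cycle in $O(d)$ variables. We claim that
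\begin{align}
\deg W^b\leq C^d(k/d)^{b/2}. \label{degW}
\end{align}

It is enough to prove this over one chart. Let $p$ be the Weierstrass polynomial of $\Delta(x(t))$. Its degree $e$ is at most $Cd$. On $\cB_k$ we have $F(x)=t^kG$, and the coefficients of $G$ generate the same ideal as the $\nu_l$. The jets with $p(0)\neq0$ are dense in $\Sigma_k$. So by Section \ref{approx}, $\cB_k$ is, up to free formal variables, the completion of the closure of the graph of $G=t^{-k}\Phi$ over $\cL_e$.

We have seen that $\cB_k$ is also the product of $\cS_k$ with free variables. Both decompositions respect the ideal of the $\nu_l$. Hence $\cN$ and the completion of $\cN_{e,k}$ agree up to free variables. After we pass to normal cones along the fixed locus, the two systems of coordinates differ by a linear substitution in each level. Its coefficients are rational functions on $S$ of bounded degree. Passing to a normal cone along a linear subspace does not increase the degree, and such a substitution multiplies the degree by at most $C^d$.

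By Lemma \ref{strata}, the order of $p$ at $0$ on a component of $\cN^b$ is at most $C_0b$. Apply Lemma \ref{degree} with a fixed $\mu\geq2C_0$ and $j=b/2$ (for $e=0$ there is nothing to prove). Since $\sum_{i\leq b/2}k^i/i!\leq\exp(d)\,(k/d)^{b/2}$, we obtain (\ref{degW}).

A Gr\"obner degeneration in the coordinates of $E_{top}$ replaces $W^b$ by a sum of cycles $W_J\times\Aff^J$. Here $\Aff^J$ is a coordinate subspace, $W_J\subset E_{low}$ is effective, and the total degree does not increase. We have $\dim W_J=d^*-(|J|-r_0)$, and so $|J|-r_0\geq b$. The coordinates in $J$ have levels between $k/2$ and $2k$.

Degenerate $W_J$ further to products of subvarieties of $S$ with coordinate subspaces. The class on $X$ of such a subvariety has norm at most a constant times its degree. Each level is carried by at most $M$ coordinates of $E_{low}$. So the product of the levels of any $m\leq Cd$ of them is at least $d^m/C^d$ in absolute value. Thus $\|s(W_J)\|\leq C^dd^{-\dim W_J}\deg W_J$. Also $\|\prod_{l<D}e_l\|\leq C^dd^{ND}$. Altogether
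\begin{align}
\Big\|k^{r_0}s(W_J\times\Aff^J)\prod_{l=1}^{D-1}e_l\Big\|\leq\frac{C^d}{d^d}\Big(\frac dk\Big)^{|J|-r_0}\deg W_J . \label{term}
\end{align}
By (\ref{degW}) and (\ref{term}), the class (\ref{norm}) has norm at most $C^d/d^d$, uniformly in $k$. This bound is summable over $\beta$, so we may pass to the limit in each term (\ref{res}) separately.

Fix $\beta$. By the same inequalities the terms with $|J|>r_0$ tend to $0$. The terms with $|J|=r_0$ come from $\cN^0$. Their cycles $W_J$ add up to the normal cone of $\sum_Yn_Y[Y]$. Here $Y$ runs through the components of $\cQ_\beta$ of dimension $d^*$, and $n_Y$ is the Samuel multiplicity of $\cS_k$ along $\{\nu=0\}$ at the generic point of $Y$.

At this point $x(0)\in P$. So $\cS_k$ is smooth there, and $\{\nu=0\}$ coincides with $\cQ_\beta$. By the product structure of $\cL_e$, the germ of $\cQ_\beta$ is, up to smooth factors, a product over the base points. The factor at a base point of class $\gamma$ is the finite dimensional model of the arc space of $V$ at $t^\gamma y(t)$, where $y$ is a general arc in $P$. Let $n_\gamma$ be the Samuel multiplicity of a smooth ambient space along this model. It does not depend on the ambient space, and such multiplicities are multiplicative in products. Hence $n_Y=\prod_\gamma n_\gamma^{j_\gamma}$ on the image of (\ref{sym}).

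The coordinates of $\mathrm{Sym}^j\widehat{\Aff}^1$ have levels $-1,\dots,-j$, so its Segre class is $(-1)^j/j!$. Lemmata \ref{strata} and \ref{virtual} now show that (\ref{norm}) tends to
\begin{align*}
\hG\sum_{(j_\gamma)}\ \prod_{\gamma\in\Lambda}\frac{(-n_\gamma)^{j_\gamma}}{j_\gamma!}\;J_{\beta-\sum j_\gamma\gamma}.
\end{align*}
Multiply by $e^{\omega-\omega\cdot\beta}$, integrate over $X$ and sum over $\beta$. The result is (\ref{lim}), and Theorem \ref{jets} is proved.

\end{document}
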